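\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\A{\mathbb A}
\def\O{\mathcal O}
\def\L{\mathcal L}
\def\CH{\mathrm{CH}}
\def\AJ{\mathrm{AJ}}
\def\Pic{\mathrm{Pic}}
\def\Sp{\mathrm{Sp}}
\def\bw#1{{\textstyle\bigwedge^{#1}}}

\begin{document}
\title[Real conic bundles]{Real conic bundles without a decomposition of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct real threefolds which are rational over $\C$, unirational over $\R$ and have trivial unramified cohomology, but which are not universally $\CH_0$-trivial, and hence not retract rational. The obstruction is a parity condition for one-cycles on the quadratic twist of a real Jacobian.
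\end{abstract}
\keywords{Decomposition of the diagonal, real threefolds, Ceresa cycle, vanishing cycles}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over $\R$ such that $X_\C$ is rational, and put $G:=\mathrm{Gal}(\C/\R)$. If $X$ is rational, stably rational or retract rational over $\R$, then it is \emph{universally $\CH_0$-trivial}: the degree map $\CH_0(X_F)\to\Z$ is bijective for every field $F\supset\R$ (\cite{CTP1}, 1.5). The standard way to disprove this property is to find a $G$-module $N$ for which one of the maps to unramified cohomology
\[
H^i(G,N)\longrightarrow H^i_{\mathrm{nr}}(X,N)\tag{$*$}
\]
is not bijective. This covers the obstructions given by the Brauer group and by the number of components of $X(\R)$. In dimension $\le2$ there is no other obstruction even to rationality, by a theorem of Comessatti. In dimension $3$, Benoist and Wittenberg \cite{BW1} found irrational conic bundles for which all the maps $(*)$ are bijective. Their proof uses the method of Clemens and Griffiths, which does not address universal $\CH_0$-triviality. As they point out, the specialization method is not available over $\R$, whose non-trivial valuations have algebraically closed residue fields.

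This leaves the question whether the bijectivity of $(*)$ forces a $\C$-rational real variety to be universally $\CH_0$-trivial. In this paper we answer it in the negative, already in dimension $3$. We use conic bundles of the kind introduced in \cite{BW1}, and an argument of Voisin \cite{V2} which turns a decomposition of the diagonal into a one-cycle of minimal class on the intermediate Jacobian. Such a cycle exists over $\C$, and the point is to show that none is compatible with the real structure.

\subsection{Existence result}
Our first main result is the following.

\begin{thm}\label{thm:exist}
There is a smooth projective threefold $X$ over $\R$ with the following properties.
\begin{enumerate}
\item $X$ is rational over $\C$ and unirational over $\R$.
\item $X(\R)$ is diffeomorphic to the real locus of a smooth projective $\R$-rational threefold.
\item The map $(*)$ is bijective for every $i\ge0$ and every $G$-module $N$.
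\item $X$ is not universally $\CH_0$-trivial. In particular it is neither retract rational nor stably rational over $\R$.
\end{enumerate}
\end{thm}

\noindent
The examples are smooth models of $x^2+y^2=f(u,v)$, where $f$ is a very general non-negative sextic with five real zeros (cf.\ \S\ref{sec:example}). Property (4) holds in the following more general setting. Let $S$ be a smooth projective real surface with $S_\C$ rational, let $\mathcal N$ be a line bundle on $S$, and let $f$ be a section of $\mathcal N^{\otimes2}$ whose zero scheme $C$ is a smooth geometrically connected curve. We consider the smooth threefold
\begin{equation}\label{eq:X}
X:=\{x^2+y^2=fz^2\}
\end{equation}
in the bundle of lines of $\mathcal N\oplus\mathcal N\oplus\O_S$.

\begin{thm}\label{thm:conic}
If $C_\C$ is a very general curve of genus $g\ge5$ $($cf.\ $\S\ref{not:general})$, then the threefold \eqref{eq:X} is not universally $\CH_0$-trivial.
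\end{thm}

\subsection{One-cycles on twisted Jacobians}
Let $C$ be a smooth projective geometrically connected real curve, let $J$ be the Jacobian of $C_\C$, and let $\theta\in H_2(J,\Z)$ be the class of an Abel--Jacobi image of $C_\C$. Let $\sigma$ be complex conjugation. For a cycle $Z$ on $J$ put $Z^-:=(-1)_*Z$. The quadratic twist of the Jacobian of $C$ is $J$ with the real structure $-\sigma$, and its cycles are those with $\sigma Z=Z^-$. Our second main result is the following.

\begin{thm}\label{thm:parity}
Assume that $C_\C$ is very general of genus $g\ge5$. Let $Z$ be a one-cycle on $J$ of class $m\theta$ such that $\sigma Z$ is algebraically equivalent to $Z^-$. Then $m$ is even. In particular, no odd multiple of $\theta$ is the class of a real one-cycle on the quadratic twist of the Jacobian of $C$.
\end{thm}

\subsection{Reduction to a statement over $\C$}
We explain where the parity comes from. Let $C$ now be a complex curve, embedded in its Jacobian $J$. Let $P(C)$ be the intermediate Jacobian of the Hodge structure $H_3(J,\Z)/\theta\wedge H_1(J,\Z)$. The Abel--Jacobi map induces a homomorphism $\alpha$ from the group of homologically trivial one-cycles on $J$ to $P(C)$. The \emph{Ceresa class} $\kappa:=\alpha(C-C^-)$ does not depend on the base point of the embedding.

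\begin{thm}\label{thm:AJ}
If $C$ is very general of genus $g\ge5$, then the image of $\alpha$ is the infinite cyclic group generated by $\kappa$.
\end{thm}

\noindent
The deduction of Theorem \ref{thm:parity} is short, and we give it at once.

\begin{proof}[Proof of Theorem \ref{thm:parity}]
We write $C$ for an Abel--Jacobi image of $C_\C$. Since $\alpha$ is continuous in families and has countable image, it kills algebraically trivial cycles. Complex conjugation acts on $P(C)$ compatibly with $\alpha$, and it fixes $\kappa$ because $\sigma C$ is a translate of $C$. The involution $-1$ of $J$ acts on $P(C)$ by $-1$. Write $\alpha(Z-mC)=n\kappa$ with $n\in\Z$. Then
\[
\alpha(\sigma Z-mC)=n\kappa,\qquad \alpha(Z^--mC)=-n\kappa-m\kappa .
\]
These two elements are equal by assumption. Hence $m=-2n$.
\end{proof}

\subsection{Comparison with known results}
The threefolds \eqref{eq:X} with $C$ non-hyperelliptic were shown to be irrational in \cite{BW1}, \S3. Theorem \ref{thm:exist} with (4) replaced by irrationality is Theorem 1.3 of that paper. Colliot-Th\'el\`ene and Pirutka \cite{CTP2} studied the $\C$-rational threefolds $x^2+y^2+z^2=u\,p(u)$ and proved that many of them are universally $\CH_0$-trivial. Benoist and Pirutka \cite{BP} found members of this family which are not, but over a non-archimedean real closed field. Our results do not apply to that family, whose discriminant curves are hyperelliptic.

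Over $\C$, Engel, de Gaay Fortman and Schreieder \cite{EGFS} proved by a degeneration argument that the minimal curve class of a very general principally polarized abelian variety of dimension $\ge4$ is not algebraic. In Theorem \ref{thm:parity} the class is algebraic over $\C$. A bound on the genus is needed there, because the minimal class of a real principally polarized abelian threefold is always that of a real cycle \cite{dGF}. We do not treat genus $4$.

Hain \cite{H1} determined the normal functions on the moduli spaces of curves with level structure. For Theorem \ref{thm:AJ} we must allow arbitrary branched covers of the moduli space, and we must keep track of torsion. For the first point we use the infinitesimal method of Green \cite{Gr} and Voisin (\cite{V1}, Ch.\ 7), which Collino and Pirola \cite{CP} applied to the Ceresa cycle. For the second we follow an idea of Bloch and Esnault \cite{BE}: torsion classes of algebraic origin die in the top quotient defined by vanishing cycles, and large monodromy then forces them to be zero. They use $p$-adic vanishing cycles and torsion cycles. We use a complex degeneration, and only assume the Abel--Jacobi invariant to be torsion.

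\subsection{Guide for the readers}
In \S\ref{sec:prelim} we recall facts on normal functions and on the Johnson homomorphism. In \S\ref{sec:koszul} we prove Theorem \ref{thm:AJ} with rational coefficients, by a computation of Koszul cohomology. In \S\ref{sec:torsion} we remove the denominators. The conic bundles are studied in \S\ref{sec:conic}, which uses only Theorem \ref{thm:parity} from the earlier sections.

\section*{Notation and conventions}

\subsection{}\label{not:general}
We fix $g\ge5$. Let $\Gamma_g$ be the mapping class group of a closed surface of genus $g$. Let $M$ be the open subset of the moduli space consisting of the curves which have no automorphisms and have Clifford index $\ge2$. It is dense, smooth and carries a universal curve. A statement holds for a \emph{very general} curve if it holds outside a countable union of proper closed analytic subsets of $M$. For a dense Zariski open $U\subset M$ the map $\pi_1(U)\to\Gamma_g$ is surjective. Hence for a connected variety $T$ \'etale over $M$, the image of $\pi_1(T)$ in $\Gamma_g$ has finite index.

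\subsection{}
Cohomology is singular cohomology of complex points. A \emph{family of one-cycles} on a smooth projective $T$-scheme is an integral combination of closed subschemes which are flat of relative dimension one over $T$. In \S\S\ref{sec:prelim}--\ref{sec:torsion} all varieties are complex.

\section{Preliminaries}\label{sec:prelim}

This section collects what we need about the lattice underlying $P(C)$ and about the monodromy of the Ceresa class.

\subsection{The lattice $\Lambda$}
Put $H:=H_1(C,\Z)$ and choose a symplectic basis $a_i,b_i$. Then $H_k(J,\Z)=\bw kH$ and $\theta=\sum a_i\wedge b_i$. Put
\[
\Lambda:=\bw3H/\theta\wedge H .
\]
We identify $\bw3H$ with its dual by $\langle x_1\wedge x_2\wedge x_3,y_1\wedge y_2\wedge y_3\rangle=\det(x_i\cdot y_j)$. Let $\chi:\bw3H\to H$ be the contraction $x\wedge y\wedge z\mapsto(x\cdot y)z+(y\cdot z)x+(z\cdot x)y$.

\begin{lem}\label{lem:lattice}
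The group $\Lambda$ is free, and the dual of $\Lambda$ $($resp.\ of $\Lambda/2)$ is the kernel of $\chi$ $($resp.\ of $\chi\bmod2)$. The kernel of $\chi$ is generated by the $\Sp(H)$-orbit of $a_1\wedge a_2\wedge a_3$.
\end{lem}

\begin{proof}
The map $\chi$ is surjective and is the transpose of $\theta\wedge$ up to sign, which gives the first assertion. Let $x_i$ stand for $a_i$ or $b_i$. The kernel of $\chi$ is generated by the elements $x_i\wedge x_j\wedge x_k$ and $x_i\wedge(a_j\wedge b_j-a_k\wedge b_k)$ with $i,j,k$ distinct. Modulo elements of the first kind, the latter equals $x_i\wedge(a_j+a_k)\wedge(b_j-b_k)$. So the kernel is generated by wedges of bases of primitive isotropic sublattices, and these form one orbit.
\end{proof}

\subsection{Normal functions}\label{sec:nf}
We refer to \cite{V1}, Ch.\ 7 and \cite{H2}, \S2 for the following. By Poincar\'e duality on $C$ we regard $\Lambda$ as a Hodge structure of weight $3$, so that $P(C)=\Lambda_\C/(F^2+\Lambda)$. If $J_1$ is the intermediate Jacobian of $H_3(J,\Z)$, there is an exact sequence
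\begin{equation}\label{eq:J1}
0\longrightarrow J\longrightarrow J_1\longrightarrow P(C)\longrightarrow0 .
\end{equation}
The first map sends $x$ to $\AJ(C_x-C)$, where $C_x$ is the translate of $C$ by $x$.

Let $T$ be connected and \'etale over $M$, and let $(\L,\nabla,F^\bullet)$ be the holomorphic bundle with fibres $\Lambda_\C$. A \emph{normal function} is a holomorphic section of $\L/(F^2+\Lambda)$ whose local lifts $\tilde\nu$ to $\L$ satisfy $\nabla\tilde\nu\in F^1\otimes\Omega^1_T$. A family $(Z_t)$ of homologically trivial one-cycles on the Jacobians gives a normal function $t\mapsto\alpha(Z_t)$. We call such normal functions \emph{algebraic}. The Ceresa class is a normal function $\kappa$ on $M$, which is algebraic locally for the \'etale topology.

A normal function $\nu$ lifts to a section $\tilde\nu$ of $\L/F^2$ on the universal cover of $T$. This defines a crossed homomorphism
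\[
c_\nu:\pi_1(T)\longrightarrow\Lambda,\qquad\gamma\longmapsto\gamma\tilde\nu-\tilde\nu .
\]
Since $\kappa$ is defined equivariantly on Teichm\"uller space, $c_\kappa$ comes from $\Gamma_g$.

\subsection{The Johnson homomorphism}
Let $I_g$ be the kernel of the surjection $\Gamma_g\to\Sp(H)$, and write $T_b$ for the Dehn twist along $b$.

\begin{thm}[Johnson \cite{Jo}, Hain \cite{H1}]\label{thm:johnson}
\begin{enumerate}
\item There is a surjective homomorphism $\tau:I_g\to\Lambda$ with the following property. If disjoint non-separating curves $b,b'$ bound a subsurface of genus one containing classes $x,y$ with $x\cdot y=1$, then $\tau(T_bT_{b'}^{-1})=\pm\, x\wedge y\wedge[b]$.
\item The restriction of $c_\kappa$ to $I_g$ is $\pm2\tau$.
\end{enumerate}
\end{thm}

\noindent
Extensions of $\tau$ to $\Gamma_g$ were studied by Morita \cite{Mo}. We need to know that the factor $2$ cannot be removed, and we include a direct proof.

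\begin{lem}\label{lem:morita}
No odd multiple of $\tau$ extends to a crossed homomorphism $\Gamma_g\to\Lambda$.
\end{lem}

\begin{proof}
Otherwise there is a crossed homomorphism $k:\Gamma_g\to\Lambda/2$ extending $\tau\bmod2$. Let $\iota$ be a hyperelliptic involution and put $u:=k(\iota)$. Since $\iota$ acts trivially on $\Lambda/2$, we have
\begin{equation}\label{eq:comm}
\tau(\phi\iota\phi^{-1}\iota^{-1})=(\phi-1)u\quad\text{in }\Lambda/2,\qquad\phi\in\Gamma_g .
\end{equation}
Identify $H/2$ with the group of even subsets of the set $\{1,\dots,2g+2\}$ of branch points, modulo complements. The intersection form is the parity of the intersection. The centralizer of $\iota$ acts on $H/2$ through the full symmetric group, and it fixes $u$ by \eqref{eq:comm}.

Let $H'\subset H/2$ be the space of even subsets of $\{1,\dots,7\}$. By Lemma \ref{lem:lattice},
\[
u'(w):=\big\langle u,\;w+\chi(w)\wedge\{8,9\}\wedge\{9,10\}\big\rangle
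\]
is a well-defined $\mathfrak S_7$-invariant linear form on $\bw3H'$. For a four-element subset $I=\{i,j,k,l\}$ put $e_I:=\{i,l\}\wedge\{j,l\}\wedge\{k,l\}$. The $e_I$ span $\bw3H'$ and are conjugate under $\mathfrak S_7$. In $\bw3(\Z/2)^7$ the element $e_I$ is the boundary of the simplex $I$, so the sum of the $e_I$ over the five subsets $I$ of a five-element set is zero. Since five is odd, $u'=0$.

Now let $b$ and $\iota b$ be the two lifts of a loop enclosing the branch points $1,2,3,4$. By \eqref{eq:comm} and Theorem \ref{thm:johnson} (1),
\[
(T_b-1)u=\{1,2\}\wedge\{2,3\}\wedge\{3,4\}.
\]
This element pairs to $1$ with $w:=\{1,5\}\wedge\{2,6\}\wedge\{3,7\}$. But $w$ and $T_b^{-1}w$ lie in $\bw3H'$ and are killed by $\chi$, so the pairing equals $u'(T_b^{-1}w-w)=0$. This is a contradiction.
\end{proof}

\section{Koszul cohomology and normal functions}\label{sec:koszul}

In this section we prove that all normal functions are proportional to the Ceresa class.

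\subsection{Statement of the results}
The aim is the following theorem.

\begin{thm}\label{thm:rational}
Let $T$ be connected and \'etale over $M$, and let $\nu$ be a normal function on $T$. Then $n\nu=m\kappa$ for some integers $n>0$ and $m$.
\end{thm}

\noindent
We will deduce it from a statement about a single curve $C$ of Clifford index $\ge2$. Let $K$ be the canonical bundle and put $V:=H^0(C,K)$. We compute in the exterior algebra $R$ of $V\oplus V^*$, which is the graded algebra of $\bigwedge H_\C$ for the Hodge filtration. After rescaling, $\theta$ is the identity tensor in $V\otimes V^*$. The graded pieces $L^j$ of $\Lambda_\C$ are
\begin{align*}
L^3&=\bw3V,& L^2&=(\bw2V\otimes V^*)/\theta\wedge V,\\
L^0&=\bw3V^*,& L^1&=(V\otimes\bw2V^*)/\theta\wedge V^*.
\end{align*}
Put $\Omega:=H^0(C,K^{\otimes2})$, the cotangent space of the moduli space. The connection induces complexes, placed in degrees $0,1,2$,
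\[
\mathcal K^j:\quad L^j\overset{\bar\nabla}\longrightarrow L^{j-1}\otimes\Omega\overset{\bar\nabla}\longrightarrow L^{j-2}\otimes\bw2\Omega\qquad(j=2,3,4;\ L^4=0).
\]

\begin{prop}\label{prop:koszul}
\begin{enumerate}
\item $H^0(\mathcal K^j)=0$ for $j=2,3$, and $H^1(\mathcal K^j)=0$ for $j=3,4$.
\item $\dim H^1(\mathcal K^2)\le1$.
\item Let $\delta$ be a $1$-cocycle of $\mathcal K^2$ which is not a coboundary, and let $\eta\in\Omega$. If $\eta\wedge\delta$ lies in $\bar\nabla(L^2\otimes\Omega)$, then $\eta=0$.
\end{enumerate}
\end{prop}

\subsection{Projection from a point}
Let $\hat C\subset V^*\setminus\{0\}$ be the cone over the canonical curve. It spans $V^*$. Sections of $K^{\otimes d}$ are the regular functions on $\hat C$ which are homogeneous of degree $d$. For $p\in V^*$, let $\iota_p$ be the antiderivation of $R$ which is $p$ on $V$ and zero on $V^*$. Then $\iota_p\theta=p$, so the derivation $D_p:=p\wedge\iota_p$ kills $\theta$ and acts on $\bigoplus L^j$. The derivative of the period map is dual to the multiplication $V\otimes V\to\Omega$. Hence, up to non-zero constants,
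\[
(\bar\nabla y)(p)=D_py,\qquad(\bar\nabla\delta)(p,q)=D_p\delta(q)-D_q\delta(p)\qquad(p,q\in\hat C).
\]
We also write $p\wedge R$ for the image of this ideal in $L^j$.

If $A\subset V^*$ has dimension $\le2$, then $\theta$ has rank $\ge3$ modulo $A$. Hence for $v\in V$ and $u\in V^*$,
\begin{equation}\label{eq:rank}
\theta\wedge v\in A\wedge R\ \Rightarrow\ v=0,\qquad\theta\wedge u\in A\wedge R\ \Rightarrow\ u\in A .
\end{equation}
In particular, for linearly independent $p,q$ the natural maps
\begin{equation}\label{eq:inj}
\bw2V\otimes\langle p,q\rangle\longrightarrow L^2,\qquad V\otimes(p\wedge q)\longrightarrow L^1
\end{equation}
are injective.

In the rest of this subsection we fix $p\in\hat C$, lying over $x\in C$. Put $W:=V^*/\C p$, and denote reduction modulo $p$ by a bar.

\begin{lem}\label{lem:proj}
\begin{enumerate}
\item A linear map $\beta:V^*\to W$ with $\bar q\wedge\beta(q)=0$ for all $q\in\hat C$ is a multiple of the projection.
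\item A linear map $\beta:V^*\to\bw2W$ with $\bar q\wedge\beta(q)=0$ for all $q\in\hat C$ has the form $\beta(q)=\bar q\wedge u$ with $u\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $C$ is neither hyperelliptic nor trigonal, $K(-x)$ is very ample. Its space of sections is $W^*$, so there is an exact sequence of vector bundles
\begin{equation}\label{eq:Q}
0\longrightarrow K^{-1}(x)\longrightarrow W\otimes\O_C\longrightarrow Q\longrightarrow0 .
\end{equation}
In (1), $\beta$ is a section of the subbundle $\O_C(x)$ of $W\otimes K$, and $h^0(\O_C(x))=1$.

In (2), $\beta$ is a section of the subbundle $Q(x)$ of $\bw2W\otimes K$. It suffices to show that $W=H^0(W\otimes\O_C(x))\to H^0(Q(x))$ is surjective. By \eqref{eq:Q} and Serre duality, this is equivalent to the surjectivity of
\[
H^0(K(-x))\otimes H^0(K(-x))\longrightarrow H^0(K^{\otimes2}(-2x)).
\]
By Green and Lazarsfeld (\cite{GL}, Theorem 1), a very ample line bundle $\mathcal A$ of degree $\ge2g+1-2h^1(\mathcal A)-\mathrm{Cliff}(C)$ is normally generated. This applies to $K(-x)$, which has degree $2g-3$ and $h^1=1$.
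\end{proof}

\begin{lem}\label{lem:L2}
Let $y\in L^2$ satisfy $D_qy\in p\wedge R$ for all $q\in\hat C$. Then $y\in p\wedge\bw2V$.
\end{lem}

\begin{proof}
Lift $y$ to $\bw2V\otimes V^*$. For $q\notin\C p$ we have $\bar q\wedge\iota_q\bar y=\bar\theta\wedge u$ for some $u\in W$, and $u\in\C\bar q$ by \eqref{eq:rank}. So the section $q\mapsto\iota_q\bar y$ of $K\otimes V\otimes Q$ is a multiple of the nowhere vanishing section $\bar\theta$ of $V\otimes Q$. The factor is an element $\mu\in H^0(K)=V$. Since $\iota_q(\theta\wedge\mu)=q\wedge\mu+q(\mu)\theta$, we may replace $y$ by $y-\theta\wedge\mu$ and assume that $\bar q\wedge\iota_q\bar y=0$ for all $q\in\hat C$.

By Lemma \ref{lem:proj} (1), there is $v\in V$ with $\iota_q\bar y=v\wedge\bar q$ for all $q\in V^*$. Applying $\iota_q$ again gives $q(v)\bar q=0$ for all $q$. Hence $v=0$ and $\bar y=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:koszul}}
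We first show (1). The vanishing of $H^0(\mathcal K^3)$ and of $H^1(\mathcal K^4)$ follows from the injectivity of the first map in \eqref{eq:inj}. An element of $H^0(\mathcal K^2)$ lies in $p\wedge\bw2V$ for every $p$ by Lemma \ref{lem:L2}, so it is zero for the same reason.

Let $\epsilon$ be a $1$-cocycle of $\mathcal K^3$. Since $D_q\epsilon(p)=D_p\epsilon(q)\in p\wedge R$, Lemma \ref{lem:L2} gives $\epsilon(p)=p\wedge\zeta(p)$ for a unique $\zeta(p)\in\bw2V$. The function $\zeta$ is regular and homogeneous of degree one, hence linear. By the cocycle condition and the second injection in \eqref{eq:inj}, we have $\iota_p\zeta(q)=-\iota_q\zeta(p)$. Therefore $\zeta(p)=\iota_py$ for some $y\in\bw3V$, and $\epsilon=\bar\nabla y$.

We next show (2). Let $\delta$ be a $1$-cocycle of $\mathcal K^2$. Fix $p$ and lift $\delta(p)$ to $V\otimes\bw2V^*$. We have $q\wedge\iota_q\delta(p)\in p\wedge R$ for all $q\in\hat C$. By Lemma \ref{lem:proj} (2), the lift is congruent modulo $p$ to an element of $\theta\wedge V^*$. Thus
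\begin{equation}\label{eq:delta}
\delta(p)\in p\wedge(V\otimes V^*)\quad\text{in }L^1 .
\end{equation}
By \eqref{eq:rank}, the kernel of $p\wedge:V\otimes(V^*/\C p)\to L^1$ is spanned by $\theta$. Put $Q_0:=(V^*\otimes\O_C)/K^{-1}$ and define a vector bundle $\mathcal G$ by
\[
0\longrightarrow K\overset{\theta}\longrightarrow K\otimes V\otimes Q_0\longrightarrow\mathcal G\longrightarrow0 .
\]
By \eqref{eq:delta}, $\delta$ is a section of $\mathcal G$. Let $e(\delta)\in H^1(K)=\C$ be its image under the connecting map. It is enough to prove:
\begin{equation}\label{eq:e}
e(\delta)=0\quad\text{if and only if $\delta$ is a coboundary.}
\end{equation}
The map $H^0(K)\otimes V^*\to H^0(K\otimes Q_0)$ is surjective, because $H^1(\O_C)\to H^1(K)\otimes V^*$ is the Serre duality isomorphism. Hence $e(\delta)=0$ if and only if $\delta(p)=p\wedge\phi(p)$ for a linear map $\phi:V^*\to V\otimes V^*$. Put $\Phi(p,q):=\iota_q\phi(p)\in V^*$. The coboundaries are the cocycles obtained from alternating $\Phi$. It remains to show that a cocycle with symmetric $\Phi$ is zero. In this case the cocycle condition reads $p\wedge q\wedge\Phi(p,q)=0$. By Lemma \ref{lem:proj} (1), $\phi(p)$ is a multiple of $\theta$ modulo $p$, and so $\delta(p)=0$ in $L^1$. This proves \eqref{eq:e}.

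Finally we show (3). Suppose that
\[
\eta(p)\delta(q)-\eta(q)\delta(p)=D_p\epsilon(q)-D_q\epsilon(p)
\]
with $\epsilon\in L^2\otimes\Omega$. Fix $p$ and put $\delta'(q):=\eta(p)\delta(q)+D_q\epsilon(p)$. This is a $1$-cocycle of $\mathcal K^2$ with $e(\delta')=\eta(p)e(\delta)$. By the displayed equation and \eqref{eq:delta}, its values lie in $p\wedge R$. For $q\notin\C p$, write $\delta'(q)=q\wedge\phi$ with $\phi\in V\otimes V^*$. Then $q\wedge\phi\equiv\theta\wedge u$ modulo $p$ for some $u$, and $u\in\langle p,q\rangle$ by \eqref{eq:rank}. After changing $\phi$ by a multiple of $\theta$, we get $\phi\in V\otimes\langle p,q\rangle$.

Let $Q_1\subset Q_0$ be the line subbundle generically spanned by $p$. The bundle $K\otimes V\otimes Q_1$ maps isomorphically onto a subbundle of $\mathcal G$, because $\theta$ has rank $g-1$ in every fibre of $V\otimes Q_0$. We have shown that $\delta'$ lies in this subbundle generically, hence everywhere. So $e(\delta')=0$. Since $e(\delta)\ne0$ by \eqref{eq:e}, we obtain $\eta(p)=0$. This completes the proof.\qed

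\subsection{Proof of Theorem \ref{thm:rational}}
Proposition \ref{prop:koszul} (1) has two consequences on a small ball in $T$.
\begin{enumerate}
\item[(a)] A flat section of $F^2\L$ is zero.
\item[(b)] Let $\xi$ be a $\nabla$-closed section of $F^1\L\otimes\Omega^1_T$ whose image in $L^1\otimes\Omega$ is a coboundary at every point. Then $\xi=\nabla y$ for a section $y$ of $F^2\L$.
\end{enumerate}
Indeed, (a) follows from the vanishing of $H^0$. This vanishing also shows that a pointwise coboundary is the coboundary of a holomorphic section. So in (b) we may assume that $\xi$ lies in $F^2\L\otimes\Omega^1_T$, and we conclude using $H^1(\mathcal K^3)=0$ and then $H^1(\mathcal K^4)=0$.

Choose lifts $\tilde\nu,\tilde\kappa$ to $\L$ on the ball. We claim that, after shrinking it, there are $(a,b)\in\C^2\setminus\{0\}$ and a flat section $\lambda$ with
\begin{equation}\label{eq:flat}
a\tilde\nu+b\tilde\kappa\equiv\lambda\pmod{F^2}.
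\end{equation}
If $\nabla\tilde\kappa$ gives a coboundary of $\mathcal K^2$ at every point, this follows from (b). Otherwise we may assume that it gives a coboundary at no point. By Proposition \ref{prop:koszul} (2) we can then write
\[
\nabla\tilde\nu=h\,\nabla\tilde\kappa+\nabla y+\epsilon,
\]
where $h$ is a holomorphic function, $y$ is a section of $F^2\L$, and $\epsilon$ is a section of $F^2\L\otimes\Omega^1_T$. Applying $\nabla$ gives $dh\wedge\nabla\tilde\kappa=-\nabla\epsilon$. Hence $dh=0$ by Proposition \ref{prop:koszul} (3), and the claim follows from (b) for $\nabla(\tilde\nu-h\tilde\kappa)$.

By analytic continuation, \eqref{eq:flat} holds on the universal cover of $T$. By (a) we get
\[
a\,c_\nu(\gamma)+b\,c_\kappa(\gamma)=(\gamma-1)\lambda\qquad(\gamma\in\pi_1(T)).
\]
This is a linear system in $(a,b,\lambda)$ with rational coefficients, and its only solution with $a=0$ is zero. Indeed, the image of $\pi_1(T)$ contains a subgroup of finite index in $I_g$, so $b=0$ by Theorem \ref{thm:johnson}. Then $\lambda=0$, because a subgroup of finite index in $\Sp(H)$ has no invariants in $\Lambda_\C$. So our solution spans the solution space, and we may rescale it so that $a\in\Z_{>0}$, $b\in\Z$ and $\lambda\in\Lambda$. Now \eqref{eq:flat} says that $a\nu+b\kappa=0$.\qed

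\section{Vanishing cycles and torsion}\label{sec:torsion}

In this section we show that algebraic normal functions are not torsion unless they vanish, and we complete the proof of Theorem \ref{thm:AJ}.

\subsection{Statement of the results}
We prove the following.

\begin{thm}\label{thm:torsion}
Let $T$ be connected and \'etale over $M$. An algebraic normal function of finite order on $T$ is zero.
\end{thm}

\noindent
The proof rests on a statement about the triple product of the universal curve. Let $U\subset M$ be a dense Zariski open subset, and let $Y\to U$ be the family with fibres $C_s^3$. Let $\mathcal S\subset Y$ be a closed subset whose fibres have dimension $\le1$, and put $Y^\circ:=Y\setminus\mathcal S$. We assume that the pair $(Y,\mathcal S)$ is topologically locally trivial over $U$, which holds after shrinking $U$.

\begin{lem}\label{lem:tori}
There are a point $s\in U$ and disjoint simple closed curves $a_1,a_2,a_3$ on $C_s$, with connected complement, such that:
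\begin{enumerate}
\item the torus $a_1\times a_2\times a_3$ is contained in $Y^\circ_s$;
\item every class in $H^3(Y_s^\circ,\Q)$ with finite $\pi_1(U)$-orbit vanishes on this torus.
\end{enumerate}
\end{lem}

\subsection{Proof of Theorem \ref{thm:torsion}}
We prove the theorem admitting the lemma. Let $\nu$ be a normal function of finite order which comes from a family $(Z_t)$. We may replace $T$ by any connected \'etale $T$-scheme, and do so freely. Thus we assume that the curve has a section, which gives an embedding $C\subset J$, a theta divisor $\Theta$ and a normalized Poincar\'e bundle. We also assume that $\nu$, which is a locally constant section of $\Lambda\otimes\Q/\Z$, lifts to a locally constant section $\xi$ of $\bw3H\otimes\Q/\Z$.

\emph{Step 1. We may assume that $\AJ(Z_t)=\xi_t$ in $J_1$.} By \eqref{eq:J1}, the difference $\AJ(Z_t)-\xi_t$ is a holomorphic section $x_t$ of the family of Jacobians. Intersection with $\Theta$ induces a map $J_1\to J$ whose restriction to $J$ is multiplication by $\pm(g-1)$. It sends $\AJ(Z_t)$ to the sum of the zero-cycle $Z_t\cdot\Theta_t$, which depends algebraically on $t$. So a non-zero multiple of $x_t$ is an algebraic section, and hence so is $x_t$. We replace $Z_t$ by $Z_t-(C_{x_t}-C)$.

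\emph{Step 2. Passage to $C^3$.} Let $\ell_i\in\CH^1(J\times C^3)$ be the class of the Poincar\'e bundle of the $i$-th factor. The correspondence $\ell:=\ell_1\ell_2\ell_3$ sends $Z_t$ to the class of a homologically trivial one-cycle $z_t$ on $C_t^3$. After shrinking $T$ these cycles form a family, and $\AJ(z_t)=\ell_*\xi_t\in H^3(C_t^3,\Q/\Z)$. The class of the Poincar\'e bundle lies in $H^1(J)\otimes H^1(C)$ and is the intersection form up to sign. Hence for disjoint closed curves $a_1,a_2,a_3$,
\begin{equation}\label{eq:pair}
\langle\AJ(z_t),a_1\times a_2\times a_3\rangle=\pm\langle\nu(t),a_1\wedge a_2\wedge a_3\rangle\quad\text{in }\Q/\Z .
\end{equation}

\emph{Step 3. Conclusion.} We may assume that $T$ is finite \'etale over an open set $U\subset M$, and that the image $\mathcal S\subset Y$ of the support of $(z_t)$ is as in Lemma \ref{lem:tori}. Let $t\in T$ lie over $s\in U$. There is an exact sequence of mixed Hodge structures
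\begin{equation}\label{eq:res}
0\longrightarrow H^3(C_s^3,\Z)\longrightarrow H^3(Y_s^\circ,\Z)\longrightarrow\bigoplus\Z(-2)\longrightarrow H^4(C_s^3,\Z),
\end{equation}
where the sum runs over the one-dimensional components of $\mathcal S_s$. Let $\eta_t$ be the unique lift of $z_t$ to $F^2H^3(Y_s^\circ,\C)\cap H^3(Y^\circ_s,\R)$, and let $\eta_t'$ be an integral lift. Up to sign, $\AJ(z_t)$ is the class of $\eta_t-\eta_t'$ in $H^3(C_s^3,\R/\Z)$ (cf.\ \cite{Ja}, \S9). Since $\AJ(z_t)$ is torsion and locally constant, $\eta_t$ is rational and locally constant in $t$. In particular its $\pi_1(U)$-orbit is finite.

Now take $s$ and $a_1,a_2,a_3$ as in Lemma \ref{lem:tori}. For every $t$ over $s$, the class $\eta_t$ vanishes on $a_1\times a_2\times a_3$, and $\eta_t'$ takes an integral value on it. By \eqref{eq:pair}, $\nu(t)$ is orthogonal to $a_1\wedge a_2\wedge a_3$. The set of these $\nu(t)$ is stable under $\pi_1(U)$, which acts through the whole of $\Sp(H)$. Hence each $\nu(t)$ is orthogonal to the orbit of $a_1\wedge a_2\wedge a_3$. The classes $a_i$ are part of a symplectic basis, so $\nu=0$ by Lemma \ref{lem:lattice}.\qed

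\subsection{Proof of Lemma \ref{lem:tori}}
Choose a smooth affine curve $\bar B$ with a point $0$, and a family of stable curves over $\bar B$, such that $B:=\bar B\setminus\{0\}$ maps to $U$ and the fibre over $0$ is irreducible with three nodes. The classes with finite orbit are all fixed by one subgroup of finite index. So after a finite base change we may assume that they are invariant under $\pi_1(B)$. Shrinking $\bar B$, we choose an \'etale coordinate $w:\bar B\to\A^1$ vanishing only at $0$. Let $Y^\circ_B$ be the pull-back of $Y^\circ$ to $B$.

We first construct a chart which avoids $\mathcal S$. At the $i$-th node, the family is \'etale locally given by $x_iy_i=w^{e_i}$ with $e_i\ge1$. Hence the point of the triple product formed by the three nodes has an \'etale neighbourhood $N$ which is also an \'etale neighbourhood of the origin in
\[
N_0:=\{x_iy_i=w^{e_i},\ i=1,2,3\}\subset\A^7 .
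\]
The inverse image of $\mathcal S$ in $N$ has dimension $\le2$, so some non-zero polynomial $h(x_1,x_2,x_3,w)$ vanishes on it. Take $r>\deg h$ and define $\A^4\to N_0$ by
\[
x_1=u_1,\quad x_2=x_1^ru_2,\quad x_3=x_2^ru_3,\quad w=x_3^ru_4,\quad y_i=w^{e_i}/x_i .
\]
This is a morphism sending the origin to the origin. Order the monomials of $h$ lexicographically by their exponents in $w,x_3,x_2,x_1$. In the variables $u_i$, the smallest one divides all the others. So $h$ becomes a monomial times a polynomial which is non-zero at the origin.

Let $\bar N_1$ be a small Zariski neighbourhood of the marked point in $\A^4\times_{N_0}N$. It is \'etale over $\A^4$. By the above, $N_1:=\bar N_1\setminus\{u_1u_2u_3u_4=0\}$ maps to $Y^\circ_B$. Let $\Delta^*\subset N_1$ be a small punctured polydisc at the marked point. It contains a torus
\[
\{|x_i|=\rho_i\ (i=1,2,3),\ \ w=w_0\}
\]
for suitable $\rho_i$ and $w_0$. Let $s\in U$ be the image of the point $w=w_0$ of $B$ near $0$. The image of the torus in $Y^\circ_s$ is $a_1\times a_2\times a_3$, where $a_i$ is the vanishing cycle of the $i$-th node. These curves are disjoint, and their complement is connected because the special fibre is irreducible. This gives (1).

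We prove (2) using weights \cite{D}. Let $\eta\in H^3(Y^\circ_s,\Q)$ be invariant under $\pi_1(B)$. Since $B$ is an affine curve, the Leray spectral sequence shows that $\eta$ comes from $H^3(Y^\circ_B,\Q)$. By \eqref{eq:res}, $H^3(Y_s^\circ,\Q)$ has weights $\le4$. By strictness, $\eta$ comes from $W_4H^3(Y^\circ_B,\Q)$, and the pull-back of such a lift lies in $W_4H^3(N_1,\Q)$. Let $j$ be the inclusion of $N_1$ in a smooth compactification of $\bar N_1$ in which the complement of $N_1$ is a normal crossing divisor. By the construction of the weight filtration (\cite{D}, 3.2), $W_5H^3(N_1,\Q)$ is the kernel of the map to $H^0(R^3j_*\Q)$. Therefore the lift vanishes on $\Delta^*$, and $\eta$ vanishes on the torus.\qed

\subsection{Proof of Theorem \ref{thm:AJ}}
We first show that an algebraic normal function $\nu$ on a connected \'etale $M$-scheme $T$ is an integral multiple of $\kappa$. By Theorem \ref{thm:rational} we have $n\nu=m\kappa$ with $n>0$. The difference of the two pull-backs of $\nu$ to $T\times_MT$ is algebraic and killed by $n$, so it is zero by Theorem \ref{thm:torsion}. Hence $\nu$ descends to the image $U$ of $T$ in $M$.

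On the elements of $\pi_1(U)$ which act trivially on $\Lambda$ we have $nc_\nu=mc_\kappa$. As $\Lambda$ is torsion-free, $c_\nu$ vanishes on the kernel of $\pi_1(U)\to\Gamma_g$. It therefore defines a crossed homomorphism $\Gamma_g\to\Lambda$, whose restriction to $I_g$ is $\pm(2m/n)\tau$. The number $2m/n$ is an integer because $\tau$ is surjective, and it is even by Lemma \ref{lem:morita}. So $m/n\in\Z$. Now $\nu-(m/n)\kappa$ has finite order and is algebraic locally for the \'etale topology. It vanishes by Theorem \ref{thm:torsion}.

By the theory of Hilbert schemes, all homologically trivial one-cycles on the Jacobians of the curves in $M$ occur in countably many families. We stratify the parameter spaces so that each stratum is either smooth over $M$ or does not dominate $M$. If $C$ is very general, a cycle $Z$ on its Jacobian corresponds to a point of a smooth stratum. Through this point there passes a subvariety which is \'etale over $M$, and hence $\alpha(Z)\in\Z\kappa$. Finally, no non-zero multiple of $\kappa$ vanishes identically on $M$, by Theorem \ref{thm:johnson}. So $\kappa$ has infinite order for very general $C$. This completes the proof of Theorems \ref{thm:AJ} and \ref{thm:parity}.\qed

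\section{Conic bundles over $\R$}\label{sec:conic}

In this section we deduce Theorems \ref{thm:conic} and \ref{thm:exist} from Theorem \ref{thm:parity}. For a real variety, $\sigma^*$ denotes the action of complex conjugation on the cohomology of its complex points with constant coefficients $\Z$. A real correspondence which shifts degrees by $2k$ commutes with $\sigma^*$ up to the sign $(-1)^k$.

\subsection{Decomposition of the diagonal}
The following proposition is a real version of one implication in \cite{V2}, Theorem 4.1. We write $(\ ,\ )$ for the intersection forms.

\begin{prop}\label{prop:diag}
Let $X$ be a threefold and $C$ a curve, both smooth, projective and geometrically connected over $\R$. Let $\Psi:H^1(C_\C,\Z)\to H^3(X_\C,\Z)$ be a morphism of Hodge structures of type $(1,1)$ such that
\[
(\Psi x,\Psi y)=-(x,y)\quad\text{and}\quad\sigma^*\Psi=\Psi\sigma^* .
\]
If $X$ is universally $\CH_0$-trivial, then the Jacobian $J$ of $C_\C$ carries a one-cycle $Z$ of class $-\theta$ such that $\sigma Z$ is algebraically equivalent to $Z^-$.
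\end{prop}

\begin{proof}
Applying the assumption to the field $\R(X)$, we can write the diagonal in $\CH_3(X\times X)$ as the sum of $z_0\times X$, with $z_0$ a zero-cycle, and of a cycle supported on $X\times D$ for a divisor $D$. Choose a birational morphism $\rho:X'\to X$ of smooth projective real varieties such that $\rho^{-1}(D)$ is a union of smooth real divisors $j_i:E_i\hookrightarrow X'$ meeting transversally. We pull the decomposition back to $X\times X'$ and let it act on $H^3(X_\C,\Z)$, where $z_0\times X'$ acts by zero. We obtain real cycles $\gamma_i\in\CH^2(X\times E_i)$ with
\[
\rho^*=\sum_ij_{i*}\gamma_{i*},\qquad\gamma_{i*}:H^3(X_\C,\Z)\longrightarrow H^1(E_{i,\C},\Z).
\]
The map $\gamma_{i*}\Psi$ is a morphism of Hodge structures from $H^1(J,\Z)=H^1(C_\C,\Z)$ to $H^1(E_{i,\C},\Z)$. By the universal property of the Albanese variety, it equals $g_i^*$ for a morphism $g_i:E_{i,\C}\to J$. Since $\gamma_{i*}$ anticommutes with $\sigma^*$, so does $g_i^*$. Hence $\sigma\circ g_i$ and $-g_i\circ\sigma$ differ by a translation on each connected component of $E_{i,\C}$.

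Let $E_{ii}$ be a real divisor on $E_i$ representing its normal bundle, and put $E_{il}:=E_i\cap E_l$ for $i\ne l$. Define
\[
Z:=\sum_ig_{i*}E_{ii}+\sum_{i<l}\big\{(g_i+g_l)_*E_{il}-g_{i*}E_{il}-g_{l*}E_{il}\big\}.
\]
The cycles $E_{il}$ are real. So $\sigma Z$ is obtained from $Z^-$ by translating its terms, and the two cycles are algebraically equivalent. For $x,y\in H^1(J,\Z)$ we have
\[
\int_Zx\cup y=\sum_{i,l}\int_{E_{il}}g_i^*x\cup g_l^*y=(\rho^*\Psi x,\rho^*\Psi y)=-(x,y).
\]
Thus $Z$ has class $-\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conic}}\label{sec:conicproof}
Let $\pi:X\to S$ be the projection. Over $\C$, the divisor $\pi^{-1}(C)$ is the sum of the two $\P^1$-bundles
\[
\pi_\pm:F_\pm:=\{f=x\pm\sqrt{-1}\,y=0\}\longrightarrow C_\C,
\]
which are exchanged by $\sigma$. Let $j_\pm$ be their inclusions into $X_\C$, and put $\Psi_\pm:=j_{\pm*}\pi_\pm^*$ on $H^1(C_\C,\Z)$. The normal bundle of $F_+$ has degree $-1$ on the fibres of $\pi_+$, so $(\Psi_+x,\Psi_+y)=-(x,y)$. The sum $\Psi_++\Psi_-$ is the Gysin map of $C\subset S$ followed by $\pi^*$. It vanishes because $H^3(S_\C,\Z)=0$. Hence
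\[
\sigma^*\Psi_+=-\Psi_-\sigma^*=\Psi_+\sigma^* .
\]
If $X$ were universally $\CH_0$-trivial, Proposition \ref{prop:diag} for $\Psi_+$ would contradict Theorem \ref{thm:parity}.\qed

\subsection{Proof of Theorem \ref{thm:exist}}\label{sec:example}
Let $S$ be the blow-up of $\P^2_\R$ at five real points, no three of which are collinear. It is a del Pezzo surface of degree $4$. Put $\mathcal N:=\omega_S^{-1}$. A section $f$ of $\mathcal N^{\otimes2}$ is a sextic which is singular at the five points, and a smooth zero scheme $C\subset S$ is geometrically connected of genus $5$.

The choices of the five points and of $f$ form a smooth geometrically connected real variety. Those real choices for which $f$ is positive on $S(\R)$ form an open set of its real points. This set is non-empty, because one can take for $f$ the sum of the squares of a basis of $H^0(S,\mathcal N)$. Moreover the family of curves $C$ dominates the moduli space. Indeed, a general canonical curve of genus $5$ is a quadric section of a smooth intersection of two quadrics in $\P^4$. A proper analytic subset of a connected complex manifold with a real structure has nowhere dense intersection with the real locus. By Baire's theorem, we may therefore choose the data so that $f$ is positive on $S(\R)$ and $C_\C$ is very general.

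Let $X$ be the threefold \eqref{eq:X}. It satisfies (4) by Theorem \ref{thm:conic}. We check the other properties, along the lines of \cite{BW1}.

(1) Over $\C$ the conic bundle has the sections $\Sigma_\pm:=\{z=x\pm\sqrt{-1}\,y=0\}$, so $X_\C$ is rational. Choose affine coordinates $(u,v)$ centred at one of the five points, and write $f(u,tu)=u^2h(u)$. Then $h$ is a separable quartic over $\R(t)$, and $\R(X)$ is the function field of the surface $x^2+y^2=h(u)$ over $\R(t)$. The polynomial $h(0)\in\R[t]$ is positive, hence a sum of two squares, so this surface has a smooth rational point. In characteristic $\ne2$, a conic bundle over $\P^1$ with at most seven singular fibres and a rational point is unirational \cite{KM}. Ours has four, and so $X$ is unirational over $\R$.

(2) The manifold $X(\R)$ is the circle bundle of the complex line bundle $\mathcal N(\R)\otimes\C$ on $S(\R)$. The surface $S(\R)$ is connected and non-orientable, of Euler characteristic $-4$. The Chern class of this bundle in $H^2(S(\R),\Z)=H^2(S(\R),\Z/2)$ is $w_1(S(\R))^2$, which is the Euler characteristic modulo $2$. So the bundle is trivial, and $X(\R)$ is diffeomorphic to $(S\times\P^1)(\R)$.

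(3) By \cite{BW1}, Theorem 1.4, the maps $(*)$ are all bijective for a $\C$-rational threefold if three conditions hold: $X(\R)$ has exactly one component, the cycle class map $\CH_1(X)\to H_1(X(\R),\Z/2)$ is surjective, and $\Pic(X_\C)$ is a permutation $G$-module. The first holds by (2). The second holds for every conic bundle over a $\C$-rational surface, by \cite{BW2}, Corollary 6.5.

It remains to check the third. The group $\Pic(X_\C)/\Pic(S_\C)$ is free of rank two and is generated by $\Sigma_\pm$ and $F_\pm$. The divisor of the rational section $(x\pm\sqrt{-1}\,y)/z$ of $\pi^*\mathcal N$ is $F_\pm+\Sigma_\pm-\Sigma_\mp$. Hence
\[
\Pic(X_\C)=\Pic(S_\C)\oplus\Z\Sigma_+\oplus\Z\Sigma_- .
\]
Here $G$ acts trivially on $\Pic(S_\C)$ and exchanges $\Sigma_+$ and $\Sigma_-$. This completes the proof of Theorem \ref{thm:exist}.\qed

\begin{thebibliography}{EGFS}

\bibitem[BP]{BP} O.~Benoist and A.~Pirutka, \emph{On the rationality of some real threefolds}, arXiv:2412.13624.

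\bibitem[BW1]{BW1} O.~Benoist and O.~Wittenberg, \emph{The Clemens--Griffiths method over non-closed fields}, Algebr. Geom. \textbf{7} (2020), 696--721.

\bibitem[BW2]{BW2} O.~Benoist and O.~Wittenberg, \emph{On the integral Hodge conjecture for real varieties, II}, J. \'Ec. polytech. Math. \textbf{7} (2020), 373--429.

\bibitem[BE]{BE} S.~Bloch and H.~Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. \textbf{304} (1996), 303--314.

\bibitem[CP]{CP} A.~Collino and G.~P.~Pirola, \emph{The Griffiths infinitesimal invariant for a curve in its Jacobian}, Duke Math. J. \textbf{78} (1995), 59--88.

\bibitem[CTP1]{CTP1} J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 371--397.

\bibitem[CTP2]{CTP2} J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, \emph{Certaines fibrations en surfaces quadriques r\'eelles}, preprint, 2024.

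\bibitem[D]{D} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[EGFS]{EGFS} P.~Engel, O.~de Gaay Fortman and S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[dGF]{dGF} O.~de Gaay Fortman, \emph{On the integral Hodge conjecture for real abelian threefolds}, J. Reine Angew. Math. \textbf{807} (2024).

\bibitem[Gr]{Gr} M.~Green, \emph{Griffiths' infinitesimal invariant and the Abel--Jacobi map}, J. Differential Geom. \textbf{29} (1989), 545--555.

\bibitem[GL]{GL} M.~Green and R.~Lazarsfeld, \emph{On the projective normality of complete linear series on an algebraic curve}, Invent. Math. \textbf{83} (1986), 73--90.

\bibitem[H1]{H1} R.~Hain, \emph{Torelli groups and geometry of moduli spaces of curves}, in: Current Topics in Complex Algebraic Geometry, MSRI Publ. \textbf{28}, 1995, 97--143.

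\bibitem[H2]{H2} R.~Hain, \emph{The rank of the normal functions of the Ceresa and Gross--Schoen cycles}, arXiv:2408.07809.

\bibitem[Ja]{Ja} U.~Jannsen, \emph{Mixed Motives and Algebraic $K$-Theory}, Lecture Notes in Math. \textbf{1400}, Springer, 1990.

\bibitem[Jo]{Jo} D.~Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. \textbf{249} (1980), 225--242.

\bibitem[KM]{KM} J.~Koll\'ar and M.~Mella, \emph{Quadratic families of elliptic curves and unirationality of degree 1 conic bundles}, Amer. J. Math. \textbf{139} (2017), 915--936.

\bibitem[Mo]{Mo} S.~Morita, \emph{The extension of Johnson's homomorphism from the Torelli group to the mapping class group}, Invent. Math. \textbf{111} (1993), 197--224.

\bibitem[V1]{V1} C.~Voisin, \emph{Hodge Theory and Complex Algebraic Geometry II}, Cambridge Univ. Press, 2003.

\bibitem[V2]{V2} C.~Voisin, \emph{On the universal $\CH_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. \textbf{19} (2017), 1619--1653.

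\end{thebibliography}
\end{document}
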